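# Stochastic homogenization of the Hele-Shaw problem in space–time random media

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove almost sure homogenization of the Hele-Shaw problem with velocity $V=g(x/\varepsilon,t/\varepsilon)|Du|$ in every dimension $n\ge2$. The medium is stationary and satisfies an independence condition implied by finite range of dependence in space alone, or in time alone. No regularity of the evolving free boundary is assumed. We obtain rates of convergence, algebraic for natural classes of data, which are new even for periodic media. Under finite range of dependence in time, the effective velocity is continuous, with a logarithmic modulus that is optimal. This answers questions of Požár on random media, rates and continuity.

## 1. Introduction

### 1.1. The problem and previous results

We study

$$\Delta u^\varepsilon=0\ \text{ in }\{u^\varepsilon>0\},\qquad V=g(x/\varepsilon,t/\varepsilon)\,|Du^\varepsilon|\ \text{ on }\partial\{u^\varepsilon>0\},\tag{1.1}$$

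where $V$ is the outer normal velocity. The geometric setting is that of [P].

- The domain $\Omega\subset\mathbb R^n$ has nonempty compact Lipschitz boundary. Its complement $K$ is the source.
- The initial wet set $\Omega_0\supset K$ is open with $C^{1,1}$ boundary. The set $\Omega_0\cap\Omega$ is bounded, and each of its components touches $\partial\Omega$.
- On $\partial\Omega\times[0,\infty)$ we prescribe $u^\varepsilon=\psi$, where $\psi$ is continuous, positive and nondecreasing in $t$.

For time-independent periodic media, Kim proved homogenization [K2] and an algebraic rate [K3]. Kim and Mellet [KM] treated stationary ergodic $g=g(x)$ by reducing (1.1) to an obstacle problem. Turanova and Zhang [TZ] treated more general time-independent random coefficients in one dimension.

When $g$ depends on time, that reduction is lost and the effective law is nonlinear. The best result known to us is Požár's [P]: if $g$ is periodic and $\psi$ is strictly increasing in $t$, then $u^\varepsilon$ converges to the solution of

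$$\Delta \bar u=0\ \text{ in }\{\bar u>0\},\qquad V=r(D\bar u)\ \text{ on }\partial\{\bar u>0\},\tag{1.2}$$

for a semicontinuous function $r$. He left open the random case, the rate of convergence, and the continuity or Hölder continuity of $r$. Požár and Vu [PV] call the random homogenization of such non-variational problems "probably the most important" open problem in the homogenization of free boundaries. They note that neither subadditivity nor concentration inequalities had given a way in.

### 1.2. Results

Let $g$ be a random field on $\mathbb R^n\times\mathbb R$. We assume the following, for an integer $\Lambda\ge2$ and some $R_0>0$.

- **(G1)** $\Lambda^{-1}\le g\le\Lambda$, and $g$ is $\Lambda$-Lipschitz.
- **(G2)** The law of $g$ is invariant under translations by $\mathbb Z^{n+1}$.
- **(G3)** If $A,A'\subset\mathbb R^n$ and $\operatorname{dist}(A,A')\ge R_0$, then for every $t$ the restrictions of $g$ to $A\times(-\infty,t]$ and to $A'\times[t+R_0,\infty)$ are independent.

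Condition (G3) asks for independence only of regions separated in both space and time. It holds under finite range of dependence in space alone, for example for frozen disorder with time-periodic forcing. It also holds under finite range of dependence in time alone:

- **(G3′)** For every $t$, the restrictions of $g$ to $\mathbb R^n\times(-\infty,t]$ and to $\mathbb R^n\times[t+R_0,\infty)$ are independent.

Deterministic periodic media satisfy (G2) and (G3′).

Some hypothesis beyond ergodicity is needed even for planar fronts to have a speed. For $g=g(x_1,t)$, the front of $(y(t)-x_1)_+$ obeys $y'=g(y,t)$. Bakhtin and Li [BL] constructed stationary weakly mixing positive fields for which this equation has no asymptotic speed.

Below, $u^\varepsilon$ is the unique weak solution constructed in Section 2. We show that it is a viscosity solution in the sense of [P]. Stars denote semicontinuous envelopes, and pressures are extended by zero to negative times.

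**Theorem 1.** *Assume (G1)–(G3). There are $\beta>0$ and a deterministic function $r$, depending only on the law of $g$, with*

$$\Lambda^{-1}|q|\le r(q)\le\Lambda|q|,\qquad r^*(q)\le r_*(aq)\quad(a>1),\tag{1.3}$$

*such that the following holds. Suppose that one of these conditions is satisfied:*

- **(A)** *$\psi$ is strictly increasing in $t$;*
- **(B)** *$K$ is compact and star-shaped about the origin, and $\psi=\psi(t)$, for instance $\psi\equiv1$;*
- **(C)** *(G3′) holds.*

*Then (1.2) has a deterministic viscosity solution $\bar u$ with the given data and the following property. For each $t_*$ there is a deterministic $\mathcal R(\varepsilon)\to0$ such that, with probability at least $1-C\exp(-\varepsilon_0^{-\beta})$,*

$$\bar u(x,t-\mathcal R(\varepsilon))\le u^\varepsilon(x,t)\le\bar u(x,t+\mathcal R(\varepsilon))\qquad\text{for all }x\in\Omega,\ 0<t\le t_*,\ \varepsilon\le\varepsilon_0 .\tag{1.4}$$

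*In case (B), one can take $\mathcal R=C\varepsilon^{\beta'}$ for some $\beta'>0$. If $\psi$ is uniformly Hölder in $x$, the same holds in case (A) when $\partial_t\psi\ge c>0$, and one can take $\mathcal R=C/|\log\varepsilon|$ in case (C).*

In particular, almost surely the half-relaxed limits of $u^\varepsilon$ are $\bar u_*$ and $\bar u^*$. The space–time free boundaries are graphs of continuous arrival times $T^\varepsilon$ and $\bar T$. By (1.4), $|T^\varepsilon-\bar T|\le\mathcal R(\varepsilon)$ on $\{\bar T<t_*-\mathcal R(\varepsilon)\}$, so the free boundaries converge at the same rate.

Case (A) is the hypothesis of [P]. In that case $u^\varepsilon$ and $\bar u$ are the unique viscosity solutions, by [P, Theorem 1.1], which applies to any velocity satisfying (1.3).

**Theorem 2.** *Assume (G1), (G2) and (G3′). Then*

$$|r(q)-r(q')|\le \frac{C_R}{\big|\log|q-q'|\big|}\qquad\text{for }|q|,|q'|\le R,\ 0<|q-q'|\le\tfrac12 .$$

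*For periodic $g$, the function $r$ is the effective velocity of [P]. There is a periodic Lipschitz $g$ for which this modulus is attained, so $r$ need not be Hölder continuous.*

We do not claim that the convergence rates are optimal, or that $r$ is continuous under (G3) alone.

### 1.3. Method

The proof has three main steps.

1. *Locality.* If the wet sets of two solutions are initially ordered, a weighted time integral of $(u_1-u_2)_+$ obeys the maximum principle. Lateral influence in a slab therefore decays exponentially.
2. *Concentration.* With constant boundary pressure, the slowest medium achieves in time $\Lambda^2t$ whatever the fastest achieves in time $t$. This bounds the martingale increments of a crossing time, whatever the shape of the front.
3. *Comparison.* We compare two oscillating solutions directly, at different scales and in different realizations, by regularizing their arrival times.

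The scheme of fluctuation bounds followed by approximate additivity is that of Armstrong and Cardaliaguet [AC] for local geometric motions. Its martingale method goes back to Kesten [Ke]. We also use the Baiocchi transform [EJ], sup- and inf-convolutions in the spirit of [K1], and a nonlinear time change as in [P, Appendix B]. For scalar ODEs, the logarithmic modulus and the failure of Hölder continuity are due to Ibrahim and Monneau [IM].

Replacing $g$ by $g(N\cdot,N\cdot)$ for a large integer $N$, we assume $R_0=1$. The constants $c,C$ depend on $n,\Lambda$ and, in statements about (1.1), on the data and the time horizon. We write $\xi_-=\max(-\xi,0)$.

## 2. Weak solutions

Fix $g$ satisfying (G1) and put $h=1/g$. Then $\exp(-\Lambda^2t)h(x,t)$ is nonincreasing in $t$. Results for $\varepsilon=1$ transfer to (1.1) by the scaling $u^\varepsilon(x,t)=\varepsilon u(x/\varepsilon,t/\varepsilon)$.

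### 2.1. Definition and comparison

Let $D$ be a bounded Lipschitz domain, or the product of a flat torus and a bounded interval. An *evolution* on $D\times[t_0,t_1]$ is a pair $(u,T)$, with $u\ge0$ bounded and Borel on $\overline D\times[t_0,t_1]$ and $T:D\to[-\infty,\infty]$ measurable. We require that, for all $s<t$, the function

$$w_{s,t}=\int_s^tu(\cdot,t')\,dt'$$

is continuous on $\overline D$, has locally bounded Laplacian, and vanishes a.e. on $\{T>t\}$. The *wet set* at time $t$ is $\{T\le t\}$, modulo null sets.

An evolution is a *subsolution* if

$$\Delta w_{s,t}\ge h(x,T(x))\,\mathbf 1_{\{s<T\le t\}}\qquad\text{for all }s<t.$$

Supersolutions and solutions are defined with $\le$ and $=$.

For example, let $\phi$ be smooth with $\phi_t>0$ and $D\phi\neq0$. Take $u=\phi_+$, and let $T(x)$ be the zero of $\phi(x,\cdot)$. Differentiation gives

$$\Delta w_{s,t}=\int_s^t\mathbf 1_{\{\phi>0\}}\Delta\phi\,dt'+\frac{|D\phi|^2}{\phi_t}(x,T(x))\,\mathbf 1_{\{s<T\le t\}}.\tag{2.1}$$

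So classical sub- and supersolutions are weak ones.

The next lemma is a variant of the classical $L^1$-contraction argument.

**Lemma 2.1.** *Let $(u_1,T_1)$ be a subsolution and $(u_2,T_2)$ a supersolution, with $\{T_1\le t_0\}\subset\{T_2\le t_0\}$ a.e. Put*

$$v=\int_{t_0}^{t_1}\exp(-\Lambda^2(t-t_0))\,(u_1-u_2)_+\,dt .$$

*If $F\in C(\overline D)$ is harmonic and $v\le F$ on $\partial D$, then $v\le F$ in $D$.*

*In particular, if $u_1\le u_2$ on $\partial D$, then $w^1_{s,t}\le w^2_{s,t}$ and the wet sets stay ordered.*

*Proof.* Take a uniform partition $t_0=s_0<\dots<s_N=t_1$ of mesh $\eta$. Set

$$f_j=w^1_{s_{j-1},s_j}-w^2_{s_{j-1},s_j},\qquad\chi^i_j=\mathbf 1_{\{T_i\le s_j\}},\qquad\pi_j=(\chi^1_j-\chi^2_j)_+ .$$

Let $I_j$ be the indicator of $\{f_j>0\}\cup\{\pi_j=1\}$.

We have $f_j\ge0$ a.e. on $\{\pi_j=1\}$. Also $\Delta f_j=0$ a.e. on $\{f_j=0\}$, because $f_j\in W^{2,p}_{loc}$. Kato's inequality therefore gives $\Delta(f_j)_+\ge I_j\Delta f_j$.

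Since $\chi^1_j=1$ a.e. on $\{f_j>0\}$, we have $I_j(\chi^1_j-\chi^2_j)=\pi_j$. Clearly $I_j(\chi^1_{j-1}-\chi^2_{j-1})\le\pi_{j-1}$. Hence

$$\Delta(f_j)_+\ge h(x,s_j)(\pi_j-\pi_{j-1})-C\eta\sum_{i=1,2}(\chi^i_j-\chi^i_{j-1}).$$

Let $v_\eta=\sum_j\exp(-\Lambda^2(s_j-t_0))(f_j)_+$. Sum by parts, using $\pi_0=0$ and the monotonicity of $\exp(-\Lambda^2t)h$. This gives $\Delta v_\eta\ge-C\eta$.

The function $v_\eta$ is continuous and $v_\eta\le v$, so $v_\eta\le F+C_D\eta$ in $D$. For every $x$, Lebesgue differentiation in time gives $v_\eta(x)\to v(x)$.

For the last assertion take $F=0$. The wet sets are then ordered because, up to null sets,

$$\{t_0<T_1\le t\}\subset\{w^1_{t_0,t}>0\}\subset\{w^2_{t_0,t}>0\}\subset\{T_2\le t\}.\qquad∎$$

### 2.2. Flows and existence

Fix a measurable set $E\subset D$, a measurable function $\ell:D\to[\Lambda^{-1},\Lambda]$, and continuous boundary data $\psi\ge0$, nondecreasing in $t$. Let $w(\cdot,t)\in C(\overline D)\cap W^{2,p}_{loc}$ be the unique solution of the obstacle problem

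$$w\ge0,\qquad\Delta w=\ell\,\mathbf 1_{\{w>0\}\setminus E},\qquad w=\int_{t_0}^t\psi\ \text{ on }\partial D.$$

It is the least nonnegative continuous function that dominates the boundary data and satisfies $\Delta w\le\ell\mathbf 1_{D\setminus E}$; see [F]. In particular, it is nonincreasing in $\ell$.

Put $T=t_0$ on $E$ and $T(x)=\inf\{t:w(x,t)>0\}$ off $E$. Let $u=\partial_t^-w$ be the left derivative. We call $(u,T)$ the *flow* with latent heat $\ell$.

By minimality, $w$ is convex and nondecreasing in $t$, and $0\le u(\cdot,t)\le\max\psi(\cdot,t)$. Since $\Delta w$ is continuous in $t$ as a distribution, the level sets of $T$ in $D\setminus E$ at finite times are null. Thus

$$\Delta w_{s,t}=\ell\,\mathbf 1_{\{s<T\le t\}}.\tag{2.2}$$

Conversely, an evolution satisfying (2.2) with these data is this flow, because $\Delta w=0$ a.e. on $\{w=0\}$. In particular, concatenating flows in time gives a flow.

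Taking monotone limits of difference quotients of $w$ gives the following facts.

- $u$ is nondecreasing in $t$ and lower semicontinuous, and $u^*=\partial^+_tw$.
- $u(\cdot,t)$ is harmonic in the open set $\{u(\cdot,t)>0\}=\{w(\cdot,t)>0\}$.
- $u(\cdot,t)$ is an increasing limit of continuous nonnegative subharmonic functions, and $u^*(\cdot,t)$ is subharmonic.

Whenever we use the maximum principle to bound $u(\cdot,t)$ from above, we apply it to these continuous approximations.

**Lemma 2.2.** *If $\ell_k\to\ell$ weakly-$*$ and $\mathbf 1_{E_k}\to\mathbf 1_E$ in $L^1$, then $w_k\to w$ uniformly for bounded times, and the wet sets converge in $L^1$ at each time.*

*For each $g,E,\psi$ there is a unique solution with these data. It is a flow, and it depends continuously on $(g,E)$ in the same sense.*

*Proof.* The functions $w_k$ are equicontinuous. Any limit satisfies $\Delta w\le\ell\mathbf 1_{D\setminus E}$, with equality on $\{w>0\}$, so it solves the obstacle problem. Since $\Delta w_k\to\Delta w$ weakly-$*$, we have $\int_{\{w=0\}}\Delta w_k\to0$. Together with uniform convergence, this gives convergence of the wet sets.

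It follows that $\ell\mapsto h(\cdot,\min(T_\ell,t_1))$ is continuous from the weak to the strong topology of $L^2$. Schauder's theorem gives a fixed point, which by (2.2) is a solution up to time $t_1$. Uniqueness follows from Lemma 2.1. Continuous dependence follows from uniqueness and the first assertion. ∎

### 2.3. Regularity of the arrival time

We use two standard estimates for $w\ge0$. The first is Harnack's inequality:

$$\sup_{B_\rho}w\le C\big(\inf_{B_\rho}w+\rho^2\big)\qquad\text{if }|\Delta w|\le\Lambda\text{ in }B_{2\rho}.\tag{2.3}$$

The second is nondegeneracy:

$$\sup_{B_\rho(x)}w\ge\frac{\rho^2}{2n\Lambda}\qquad\text{if }w(x)>0\text{ and }\Delta w\ge\Lambda^{-1}\text{ in }B_\rho(x)\cap\{w>0\}.\tag{2.4}$$

Hölder continuity of arrival times was proved for a tumor growth model in [CJK]. Here it follows from convexity in time.

**Lemma 2.3.** *There is $\gamma=\gamma(n,\Lambda)\in(0,\frac12]$ with the following property. For any flow, if $B_R(x)\subset D\setminus E$ and $T(x)<\infty$, then*

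$$T(x)-T(y)\le C(|x-y|/R)^\gamma\,(T(x)-t_0)\qquad\text{for all }y\in D .$$

*Proof.* Let $m(\rho)=T(x)-\inf_{B_\rho(x)}T$. For $4\rho\le R$, the function $M(t)=\sup_{B_{2\rho}(x)}w(\cdot,t)$ is convex. It vanishes at $t=T(x)-m(2\rho)$. By (2.4) it is at least $c\rho^2$ at $t=T(x)-m(\rho)$. By (2.3) it is at most $C\rho^2$ at $t=T(x)$.

Convexity gives $m(\rho)\le(1-c/C)\,m(2\rho)$. Iterate this inequality. ∎

For the data of Section 1.1, take $E=\Omega_0\cap\Omega$, set $T=0$ on $K$, and write $d(x)=\operatorname{dist}(x,\Omega_0)$. If $\Omega$ is unbounded, take $D=\Omega\cap B_R$ with zero data on $\partial B_R$. By (2.4) and the maximum principle, on any bounded time interval the wet set stays in a fixed ball once $R$ is large. So the flow is independent of $R$ and is defined for all time.

Let $u_0$ be the harmonic function in $\Omega_0\cap\Omega$ with values $\psi(\cdot,0)$ on $\partial\Omega$ and $0$ on $\partial\Omega_0$, extended by zero.

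**Lemma 2.4.** *For flows with these data, the following hold on bounded sets of space–time, uniformly in $\ell$.*

*(a) $c\,d^2\le T\le C\,d$, the function $T$ is $\gamma$-Hölder, and*

$$T(x)\ge\inf_{B_\rho(x)}T+c\rho^2\qquad\text{for }0<\rho\le d(x).\tag{2.5}$$

*Moreover $\{u>0\}=\{T<t\}$ in $\Omega\times(0,\infty)$.*

*(b) There is a modulus $\omega$ with $|u(x,t)-\psi(y,t)|\le\omega(|x-y|)$ for $y\in\partial\Omega$. It is a Hölder modulus if $\psi$ is uniformly Hölder in $x$.*

*(c) $u(\cdot,t)\to u_0$ uniformly as $t\downarrow0$.*

*Proof.* Estimate (2.5) follows from (2.4) and the bound on $u$. It implies $T\ge c\,d^2$.

The maximum principle gives $w\ge tu_0$. Hopf's lemma gives $u_0\ge c\operatorname{dist}(\cdot,\partial\Omega_0)$ in $\Omega_0\cap\Omega$. Suppose $w(x,t)=0$. If $d=d(x)$ is small, (2.3) in $B_{3d}(x)$ gives $c\,td\le Cd^2$. If $d=0$, arbitrarily small balls give $t=0$. If $d$ is not small, a chain of balls in $\Omega$ gives $t\le C$. Hence $T\le Cd$, and Lemma 2.3 gives Hölder continuity.

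Part (b) is the boundary estimate for bounded harmonic functions under an exterior cone condition, applied in $\Omega_0\cap\Omega$.

For (c), note that $u(\cdot,t)$ lies between $u_0$ and the harmonic function in $\Omega\cap\{d<C\sqrt t\}$ with boundary values $\psi(\cdot,t)$ and $0$. ∎

## 3. Concentration of crossing times

Throughout, $L$ is large and

$$\delta=\delta_L=L^{-\gamma/4}\ge L^{-1/8}.$$

For each unit vector $\nu$ fix orthonormal coordinates $(x',\xi)$ with $\xi=x\cdot\nu$. The *cell* is the box

$$\mathcal C=\{|x'|_\infty<L^4,\ |\xi|<L^2\},$$

with opposite lateral faces identified. The medium is the restriction of $g$ to the box. It may be discontinuous across the identified faces, which is harmless because Section 2 used no continuity in $x$.

Given a slope $\alpha>0$, prescribe the pressure $\alpha L^2$ on the bottom and $0$ on the top. Let $U$ be the solution starting at time $0$ from $E_0=\{\xi<0\}$, and let $W=\int_0^tU$.

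For $g\equiv\Lambda^{\pm1}$ the solution is planar. Its front solves $y'=\Lambda^{\pm1}\alpha L^2/(L^2+y)$, and $W=\frac12\Lambda^{\mp1}(y-\xi)_+^2$ for $\xi\ge0$. So every flow starting from $E_0$ satisfies

$$\xi/(\Lambda\alpha)\le T\le2\Lambda\xi/\alpha\qquad\text{for }\xi\ge0.\tag{3.1}$$

The maximum principle in $E_0$ and comparison with a plane wave give

$$\alpha\xi_-\le U\le\alpha(\Lambda\alpha t-\xi)_+ .\tag{3.2}$$

By (2.3) and (2.4), we can fix $C_0>1$ and then $C_1$ so that the following hold for any $w\ge0$ with $0\le\Delta w\le\Lambda$.

- **(H1)** If $w$ is defined in $B_{4n}(z)$ and $w(z)\ge C_0-1$, then $w>0$ in $B_{2n}(z)$.
- **(H2)** If $\Delta w\ge\Lambda^{-1}$ on $\{w>0\}\cap B_{2C_1}(p)$ and $w\not\equiv0$ in $B_{2n}(p)$, then $w(z)\ge C_0+1$ for some $z\in\mathbb Z^n\cap B_{C_1}(p)$.

For $z\in J:=\mathbb Z^n\cap B_{C_1}(L\nu)$ define

$$X^z=\inf\{t:W(z,t)\ge C_0\},\qquad\tau=\tau_L(\alpha,\nu)=\min_{z\in J}\mathbb E X^z,\qquad r_L(\alpha,\nu)=L/\tau .$$

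By Lemma 2.1, $r_L$ is nondecreasing in $\alpha$. The planar solutions give

$$(1-C/L)\,L/(\Lambda\alpha)\le X^z\le(1+C/L)\,\Lambda L/\alpha .\tag{3.3}$$

**Proposition 3.1.** *If $L^{-1/2}\le\alpha\le L^{1/2}$, then*

$$\mathbb P\big(|X^z-\mathbb EX^z|\le\delta\tau\ \text{ for all }z\in J\big)\ge1-C\exp(-cL^{\gamma/2}).$$

*Proof.* Fix $z\in J$.

*Step 1: states.* A *state* is a pair $\sigma=(E,a)$, where $E\supset E_0$ is a wet set and $a\ge0$ is a number. States are ordered componentwise. Let $S_{s,t}\sigma$ be obtained by running the solution from $E$ during $[s,t]$ and adding $w_{s,t}(z)$ to $a$.

By Section 2, these maps preserve order, compose in the natural way, and are continuous in $(g,\sigma)$. They also satisfy $S_{s,t}\sigma\ge\sigma$. Write $S_t^\pm$ for the time-$t$ maps of the media $g\equiv\Lambda^{\pm1}$. Comparison and rescaling of time give

$$S^-_{t-s}\le S_{s,t}\le S^+_{t-s},\qquad S^+_t\le S^-_{\Lambda^2t}.$$

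Let $X_s(\sigma)$ be the time needed, starting from $\sigma$ at time $s$, for the second component to become at least $C_0$. It is nonincreasing in $\sigma$ and at most $N_*:=2\Lambda L/\alpha$. For every $b\ge0$,

$$X_{k+b}(S_b^+\sigma)\le X_k(\sigma)\le b+X_{k+b}(S_b^-\sigma).\tag{3.4}$$

By (G2), $\Psi(\sigma):=\mathbb EX_k(\sigma)$ does not depend on the integer $k$. Take expectations in the right inequality of (3.4), with $\Lambda^2b$ in place of $b$. For integers $b\ge 1$ this gives

$$\Psi(\sigma)-\Lambda^2b\le\Psi(S^+_b\sigma)\le\Psi(\sigma).\tag{3.5}$$

*Step 2: leaving the explored region.* Let $\sigma_k=(E_k,a_k)=S_{0,k}(E_0,0)$. Let $A_k$ be the union of the closed unit lattice cubes that meet $E_k$ in positive measure. Put

$$b=\lceil CL^{1-\gamma}/\alpha\rceil .$$

We claim that, for $k\le2N_*$, the wet set of $S_b^-\sigma_k$ contains every point of $\mathcal C$ within distance $1$ of $A_k$.

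Run the true solution until time $k$ and the slow one afterwards. The result is a flow from $E_0$; call its arrival time $T'$. Let $x$ be within distance $1$ of $A_k$, with $\xi=x\cdot\nu>0$. Then $x$ is within distance $1+\sqrt n$ of $\{T'\le k\}$, and $\xi\le CL$ by (3.1). Lemma 2.3 with $R=\xi$, together with (3.1), gives

$$T'(x)\le k+C\xi^{1-\gamma}/\alpha\le k+b.$$

*Step 3: independence.* Let $\mathcal F_k$ be the $\sigma$-algebra generated by $\sigma_0,\dots,\sigma_k$. Fix one of the finitely many possible values $A$ of $A_k$, and let $A'=\{\operatorname{dist}(\cdot,A)\ge1\}$.

Suppose that two media agree on $A\times[0,k]$ and that $A_k=A$ for the first. The medium enters the equation only through $h(x,T(x))$ on the wet set. So the first solution also solves the second problem up to time $k$, and the two solutions coincide. Hence, for $\mathcal F_k$-measurable $Y$, the variable $Y\mathbf 1_{\{A_k=A\}}$ depends only on $g|_{A\times[0,k]}$.

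Likewise, if the wet set of $\sigma$ contains $\mathcal C\setminus A'$, then $X_{k+b}(\sigma)$ depends only on $\sigma$ and $g|_{A'\times[k+b,\infty)}$.

Both dependences are measurable. Indeed, a restriction of $g$ can be extended measurably to a medium by McShane's formula followed by truncation.

By Step 2, on $\{A_k=A\}$ the wet sets of $S_b^\pm\sigma_k$ contain $\mathcal C\setminus A'$. Therefore (G3) gives

$$\mathbb E\big[X_{k+b}(S_b^\pm\sigma_k)\,\big|\,\mathcal F_k\big]=\Psi(S_b^\pm\sigma_k).$$

*Step 4: the martingale.* We have $X^z=\min(X^z,k)+X_k(\sigma_k)$, and the first term is determined by $g|_{A\times[0,k]}$ on $\{A_k=A\}$. We add it to the generators of $\mathcal F_k$; Step 3 is unaffected. By Step 3, (3.4) and (3.5),

$$\big|\mathbb E[X^z\mid\mathcal F_k]-\min(X^z,k)-\Psi(\sigma_k)\big|\le\Lambda^2b .$$

Since $\sigma_k\le\sigma_{k+b}\le S^+_b\sigma_k$, (3.5) also gives $|\Psi(\sigma_{k+b})-\Psi(\sigma_k)|\le\Lambda^2b$.

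So the martingale $\mathbb E[X^z\mid\mathcal F_{jb}]$ has increments at most $4\Lambda^2b$. It goes from $\mathbb EX^z$ to $X^z$ in $\lceil N_*/b\rceil$ steps. Since $L^{1-\gamma}/\alpha\ge1$, we have $b\le CL^{1-\gamma}/\alpha$. Azuma's inequality now bounds the probability of a deviation $\delta\tau$ by

$$2\exp\big(-c\,\delta^2\tau^2/(bN_*)\big)\le2\exp(-c\,\delta^2L^\gamma)=2\exp(-cL^{\gamma/2}).$$

Finally, sum over the boundedly many $z\in J$. ∎

We call $(y,k)\in\mathbb Z^{n+1}$ *good* for $(L,\alpha,\nu)$ if the event in Proposition 3.1 holds for the medium $g(y+\cdot,k+\cdot)$.

## 4. The effective velocity

### 4.1. A local estimate for arbitrary solutions

Put $C_2=C_1+2n$.

**Lemma 4.1.** *Let $L^{-1/2}\le\alpha\le L^{1/2}$, and let $e,\nu$ be unit vectors with $|e-\nu|\le L^{-4}$. Write $\tau=\tau_L(\alpha,\nu)$ and $\zeta=(x-x_0)\cdot e$. Let $u$ be a solution on*

$$\{|x-x_0|<nL^4,\ |\zeta|<2L^2\}\times[t_0,t_1].$$

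*Suppose that all lattice points within distance $2L$ of $(x_0,t_0)$ are good for $(L,\alpha,\nu)$.*

*(a) Suppose that $t_1-t_0\le(1-2\delta)\tau$, that the wet set at time $t_0$ lies in $\{\zeta\le-L-C_2\}$, and that $u\le(1-\delta)\alpha(L^{7/4}-\zeta)_+$. Then $w_{t_0,t_1}=0$ in $B_1(x_0)$.*

*(b) Suppose that $t_1-t_0\ge(1+2\delta)\tau$, that the wet set at time $t_0$ contains $\{\zeta<-L+C_2\}$, and that $u\ge(1+\delta)\alpha(-L^{7/4}-\zeta)_+$. Then $w_{t_0,t_1}(x_0)>0$.*

*Proof.* By (3.3), $\delta\tau\ge1$ and $\tau\le CL^{3/2}$.

(a) Let $y$ be a lattice point nearest to $x_0-L\nu$, and let $k=\lfloor t_0\rfloor$. Let $U$ be the cell solution in $y+\mathcal C$ started at time $k$. In coordinates $(x',\xi)$ centered at $y$, we have $|\zeta-(\xi-L)|\le C_2$ on this box.

Hence the wet set of $u$ at time $t_0$ is contained in that of $U$. Also $u\le U$ on the top and bottom of the box, and $u\le2L^{5/2}$ throughout it.

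Apply Lemma 2.1 in the box, without identifying faces, with the harmonic function

$$F=CL^{5/2}\cos(\xi/L^2)\sum_{i=1}^{n-1}\frac{\cosh(x_i'/L^2)}{\cosh(L^2)}.$$

For $|x'|\le L^2$ we obtain

$$\int_{t_0}^{t_1}(u-U)_+\,dt\le CL^{5/2}\exp(CL^{3/2}-L^2)<1.\tag{4.1}$$

Since $(y,k)$ is good and $t_1-k\le(1-\delta)\tau$, we have $\int_k^{t_1}U\le C_0$ on $y+J$. So $w_{t_0,t_1}<C_0+1$ there. By (H2), $w_{t_0,t_1}=0$ in $B_{2n}(y+L\nu)\supset B_1(x_0)$.

(b) Let $z\in J$ satisfy $\mathbb EX^z=\tau$. Let $y$ be a lattice point nearest to $x_0-z$, let $k=\lceil t_0\rceil$, and define $U$ as before. Again $|\zeta-(\xi-L)|\le C_2$.

Now the wet set of $U$ at time $k$ is contained in that of $u$, and $U\le u$ on the top and bottom. So (4.1) holds for $(U-u)_+$ on the interval $[k,k+(1+\delta)\tau]\subset[t_0,t_1]$. Since $(y,k)$ is good, $w_{t_0,t_1}(y+z)\ge C_0-1$. Apply (H1). ∎

### 4.2. Passing between scales

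**Lemma 4.2.** *Let $\alpha,e,\nu$ be as in Lemma 4.1, and let $L'=L^{3/2}$. Then*

$$(1-C\delta)\,r_{L'}((1-\delta)\alpha,e)\le r_L(\alpha,\nu)\le(1+C\delta)\,r_{L'}((1+\delta)\alpha,e).$$

*Proof.* By Proposition 3.1 there is a realization in which all lattice points of $B_{L^7}\subset\mathbb R^{n+1}$ are good for $(L,\alpha,\nu)$, and the origin is good for both $(L',(1\pm\delta)\alpha,e)$. Fix it. For each of the two large cells, $\min_zX^z$ then differs from $\tau_{L'}$ by at most $\delta\tau_{L'}$.

Use the coordinates $(x',\xi)$ of the direction $e$. For integers $0\le j\le2L^{1/2}$ put $\Sigma_j=\{|x'|\le L^5-jnL^4\}$. By (3.2), the large cell solutions satisfy the pressure hypotheses of Lemma 4.1(a) and (b), respectively, whenever $0\le x_0\cdot e\le CL^{3/2}$ and $t\le CL^{3/2}/\alpha$.

Consider the slope $(1-\delta)\alpha$. By induction on $j$, Lemma 4.1(a) gives

$$W=0\quad\text{on }\Sigma_j\cap\{\xi\ge j(L+C_2)\}\ \text{ at time }j(1-2\delta)\tau .$$

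Here points with $\xi>CL^{3/2}$ are dry by (3.2). Take $j=\lfloor(L'-C_1)/(L+C_2)\rfloor$. This gives $\min_zX^z\ge(1-C\delta)L^{1/2}\tau$.

Consider the slope $(1+\delta)\alpha$. By induction, Lemma 4.1(b) shows that $\Sigma_j\cap\{\xi<j(L-C_2)\}$ is wet at time $j(1+2\delta)\tau$, with $W>0$ there for $j\ge1$. Take $j=\lceil(L'+1)/(L-C_2)\rceil$ and apply (H2) at $L'e$. This gives $\min_zX^z\le(1+C\delta)L^{1/2}\tau$. ∎

Fix a large $L_0$ and put $L_{j+1}=L_j^{3/2}$. From now on $L$ belongs to this sequence. Define $r(0)=0$ and

$$r(-\alpha\nu)=r(\alpha,\nu):=\limsup_{j\to\infty}r_{L_j}(\alpha,\nu).$$

This function is nondecreasing in $\alpha$. Since $\sum_{i\ge j}\delta_{L_i}\le C\delta_{L_j}$, iterating Lemma 4.2 gives

$$(1-C\delta)\,r((1-C\delta)\alpha,e)\le r_L(\alpha,\nu)\le(1+C\delta)\,r((1+C\delta)\alpha,e)\tag{4.2}$$

for $L^{-1/2}\le\alpha\le L^{1/2}$ and $|e-\nu|\le L^{-4}$.

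The bounds in (1.3) follow from (3.3). For the last inequality in (1.3), let $q=-\alpha\nu$. Use (4.2) to compare both $r^*(q)$ and $r_*(aq)$ with $r_L(\sqrt a\,\alpha,\nu)$, and let $L\to\infty$.

### 4.3. The local estimate at scale $\varepsilon$

Fix an $L^{-4}$-net of $[L^{-1/2},L^{1/2}]\times S^{n-1}$ of polynomial size. Let $\mathcal E_L$ be the event that all lattice points of $B_{L^{32}}\subset\mathbb R^{n+1}$ are good for all $(\alpha,\nu)$ in the net. Then

$$\mathbb P(\mathcal E_L^c)\le C\exp(-cL^{\gamma/2}).\tag{4.3}$$

For small $\varepsilon$, let $L=L(\varepsilon)$ be the largest $L_j\le\varepsilon^{-1/20}$. Thus

$$L^{-30}<\varepsilon\le L^{-20}.$$

Call a pair $(\varepsilon,g)$ *admissible* if $g\in\mathcal E_{L(\varepsilon)}$. For a large constant $C_3$, put

$$r^\pm_\varepsilon(\alpha,e)=(1\pm C_3\delta)\,r((1\pm C_3\delta)\alpha,e).$$

**Corollary 4.3.** *Let $(u,T)$ solve (1.1) for an admissible pair. Let $|x_0|\le L$, $0<t_0\le L$, $|e|=1$ and $L^{-1/3}\le\alpha\le L^{1/3}$. Write $\zeta=(x-x_0)\cdot e$, and assume $B:=B_{n\varepsilon L^4}(x_0)\subset\Omega$.*

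*(a) Let $s\ge r^+_\varepsilon(\alpha,e)$ and $t_1=t_0+(1+2\delta)\varepsilon L/s$. Suppose that $u(\cdot,t_0)=0$ in $B\cap\{\zeta>-(1+\delta)\varepsilon L\}$ and $u(\cdot,t_1)\le\alpha(2\varepsilon-\zeta)_+$ in $B$. Then $T(x_0)>t_1$.*

*(b) Suppose that $u(\cdot,t_0)\ge\alpha(-(1-\delta)\varepsilon L-\zeta)_+$ in $B$. Then*

$$T(x_0)<t_0+(1-3\delta)\,\varepsilon L/r^-_\varepsilon(\alpha,e).$$

*Proof.* Choose a net point $(\alpha',\nu)$ with $|\nu-e|\le L^{-4}$. In (a) take $\alpha'/\alpha\in[1+2\delta,1+3\delta]$, and in (b) take $\alpha'/\alpha\in[1-3\delta,1-2\delta]$.

Rescale and apply Lemma 4.1. Its pressure hypotheses hold because $u$ is nondecreasing in time. Its hypotheses on the elapsed time hold by (4.2), if $C_3$ is large.

In (a) we obtain $T\ge t_1$ in $B_\varepsilon(x_0)$, and (2.5) gives $T(x_0)>t_1$. ∎

### 4.4. Dependence on the slope

**Proposition 4.4.** *Under (G3′), for all $q$ and all small $\eta>0$,*

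$$r((1+\eta)q)\le\big(1+C/|\log\eta|\big)\,r(q).$$

*Proof.* Let $q=-\alpha\nu$. We use the notation of Proposition 3.1, with tildes for the slope $(1+\eta)\alpha$. Put

$$N=\lfloor|\log\eta|/(2\Lambda^2)\rfloor,\qquad\theta(t)=t+\eta\big(\exp(2\Lambda^2t)-1\big).$$

Then $\theta(N)\le N+1$, and

$$\theta'(t)\ge(1+\eta)\big(1+\Lambda^2(\theta(t)-t)\big)\ge(1+\eta)\frac{h(x,\theta(t))}{h(x,t)}.$$

Let $(U,T)$ be the solution of slope $\alpha$ starting from a state $\sigma$ at time $0$. Consider the evolution $(1+\eta)U(x,\theta(t))$, with arrival time $\hat T=\theta^{-1}(T)$. Changing variables in time shows that it satisfies (2.2) with

$$\ell=(1+\eta)\,h(x,\theta(\hat T))/\theta'(\hat T)\le h(x,\hat T).$$

So it is a supersolution for the slope $(1+\eta)\alpha$. Since $\theta'\ge1+\eta$, Lemma 2.1 gives

$$\sigma':=\tilde S_{0,N}\sigma\le S_{0,N+1}\sigma .$$

Let $H=\{\tilde X_0(\sigma)>N\}$. Then

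$$X_0(\sigma)\le N+1+\mathbf 1_HX_{N+1}(\sigma'),\qquad\tilde X_0(\sigma)\ge\mathbf 1_H\big(N+\tilde X_{N+1}(\tilde S^+_1\sigma')\big).$$

By (G3′), $H$ and $\sigma'$ are independent of the medium after time $N+1$. Taking expectations and using (3.5),

$$\Psi(\sigma)\le N+1+\mathbb E[\mathbf 1_H\Psi(\sigma')],\qquad\tilde\Psi(\sigma)\ge\mathbb E\big[\mathbf 1_H(N-\Lambda^2+\tilde\Psi(\sigma'))\big].$$

Let $\lambda=(N+2)/(N-\Lambda^2)$. The bounded function $\Phi=\Psi-\lambda\tilde\Psi-(N+1)$ then satisfies

$$\Phi(\sigma)\le\mathbb E[\mathbf 1_H(\Phi(\sigma')-1)].$$

Hence $\sup\Phi\le(\sup\Phi-1)_+$, which forces $\Phi\le0$. It follows that

$$\tau_L(\alpha,\nu)\le\lambda\,\tau_L((1+\eta)\alpha,\nu)+N+1.$$

Divide by $L$ and let $L\to\infty$. ∎

## 5. Convergence

### 5.1. Separation by a linear function

**Lemma 5.1.** *Let $|e|=1$ and $\zeta=y\cdot e$. Let $Z\le M$ be an increasing limit of continuous nonnegative subharmonic functions in $B_4$, with $Z=0$ in $B_1(e)$. Then there is $\alpha\in[0,CM]$ such that*

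$$Z\le\alpha\zeta_-+CM|y|^{3/2}\quad\text{and}\quad Y\ge\alpha\zeta_--CM|y|^{3/2}\qquad\text{in }B_1,$$

*for every function $Y\ge0$ on $B_4$ that is harmonic and at least $Z$ in $B_1(-e)$.*

*Proof.* A radial barrier in $B_3(e)\setminus B_1(e)$ gives $Z\le CM(\zeta_-+|y|^2)$ in $B_2$.

Let $B'=B_{1/2}(-e/2)=\{|y|^2<-\zeta\}$. Outside $B'$ we have $\zeta_-\le|y|^2$. So both estimates hold there for any $\alpha\in[0,CM]$, and $Z\le CM|y|^2$ on $\partial B'$.

In $B'$ consider the Poisson integral

$$f(y)=c_n(-\zeta-|y|^2)\int_{\partial B'}\frac{Z(y')}{|y-y'|^n}\,dS(y').$$

The maximum principle gives $Z\le f$, and Fatou's lemma gives $f\le Y$. Put

$$\alpha=c_n\int_{\partial B'}Z(y')|y'|^{-n}\,dS(y')\le CM.$$

The region $|y'|\le2|y|$ contributes at most $CM|y|^2$ to $f$ and at most $CM|y|$ to $\alpha$. On the remaining region, the two kernels differ by at most $C|y||y'|^{-n-1}$. Hence $|f-\alpha\zeta_-|\le CM|y|^2\log(2/|y|)$ in $B'$. ∎

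### 5.2. Comparison of two oscillating solutions

Fix $t_*$. For small $\varepsilon$ put

$$\kappa=\varepsilon^{\gamma/600},\qquad\Omega'=\{\operatorname{dist}(\cdot,K)>2\kappa\}.$$

**Proposition 5.2.** *For $i=1,2$, let $(u_i,T_i)$ solve (1.1) for an admissible pair $(\varepsilon_i,g_i)$ with $\varepsilon_i\le\varepsilon$. Suppose that $\mu\in[\frac12,2]$ and $\eta\in[\kappa,1]$ satisfy*

$$(1+\kappa)\,r((1+\kappa)\mu q)\le(1+\eta)\,r(q)\qquad\text{for all }q.\tag{5.1}$$

*Suppose also that*

$$u_1(x,t)\le\mu\,u_2\big(x',(1+\eta)t+\eta\big)\tag{5.2}$$

*whenever $0<t\le t_*+1$ and $x,x'$ are within distance $\kappa$ of one point of $\partial\Omega'$. Then*

$$T_2\le T_1+C\eta\quad\text{on }\{T_1\le t_*\}.$$

*In case (B), for small $\eta$ and $\lambda=1+\eta$, the same holds with $u_2$, $T_2$ and $K$ replaced by $\lambda u_2(x/\lambda,t/\lambda)$, $\lambda T_2(x/\lambda)$ and $\lambda K$.*

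*Proof.* About $u_2$ we use only the general properties of flows, the continuity of $T_2$, the bound $T_2\le C(d+\eta)$, and Corollary 4.3(b). These survive the dilation, with $\lambda\varepsilon_2$ in place of $\varepsilon_2$. Moreover $K\subset\lambda K\subset\Omega_0$ in case (B). So one proof covers both statements.

*Step 1: regularization.* Choose $d_*$ so that $T_1>t_*+1$ on $\{d>d_*\}$. Choose $t^*\ge1$ so that $T_1,T_2\le t^*$ on $\{d\le d_*+3\}$. Both can be taken to depend only on the data and $t_*$. Put

$$\varphi(z)=32\,t^*|z|^4/\kappa^4,\qquad\theta(t)=(1+\eta)t+t^*(t-t_*)_+^2,$$

$$a_1(x)=\min_{|z|\le\kappa}\big[T_1(x+z)+\varphi(z)\big],\qquad a_2(x)=\max_{|z|\le\kappa}\big[T_2(x+z)-\varphi(z)\big].$$

Let $m$ be the maximum of $a_2-\theta(a_1)$ on $\{d\le d_*+2\}$. Since $a_1\le T_1$ and $T_2\le a_2$, it suffices to show $m\le C\eta$.

Suppose instead that $m>C\eta$ with $C$ large, and let the maximum be attained at $x_0$. Then $a_1(x_0)<t_*+1$, so $d(x_0)\le d_*+\kappa$. Since $a_2(x_0)\ge m$ and $T_2\le C(d+\eta)$, we also have $d(x_0)\ge4\kappa$.

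Let $z_i$ be optimal in the definition of $a_i(x_0)$. Then $|z_i|<\kappa/2$. For $|y|\le\kappa/2$,

$$a_1(x_0+y)\le a_1(x_0)+\varphi(z_1-y)-\varphi(z_1),$$
$$a_2(x_0+y)\ge a_2(x_0)-\varphi(z_2-y)+\varphi(z_2).$$

Also $a_2\le m+\theta(a_1)$, with equality at $x_0$. We have $|D\varphi|\le C/\kappa$ and $|D^2\varphi|\le C/\kappa^2$, and both $\theta$ and $\theta^{-1}$ are $C^{1,1}$. These three inequalities therefore give two-sided expansions. With $p=-D\varphi(z_1)$,

$$\begin{aligned}a_1(x_0+y)&=a_1(x_0)+p\cdot y+O(\kappa^{-2}|y|^2),\\ a_2(x_0+y)&=a_2(x_0)+\theta'(a_1(x_0))\,p\cdot y+O(\kappa^{-2}|y|^2).\end{aligned}\tag{5.3}$$

*Step 2: bounds on the speed.* Put $x_1=x_0+z_1$ and $t_1=T_1(x_1)$. By Lemma 2.4, $t_1\ge c\kappa^2$.

Let $\rho>0$ with $|z_1|\le\rho\le\kappa/2$. Optimality of $z_1$ gives $\inf_{B_\rho(x_1)}T_1\ge t_1-C\rho^4/\kappa^4$. By (2.5), this forces $\rho\ge c\kappa^2$.

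Hence $|z_1|\ge c\kappa^2$, and so $|p|\ge c\kappa^2$. We may therefore write

$$p=e/s,\qquad|e|=1,\qquad c\kappa\le s\le C\kappa^{-2}.$$

Put $\zeta=y\cdot e$.

*Step 3: a common slope.* For $|z|\le\kappa$ define

$$Z(y)=u_1(x_1+y,t_1),\qquad Y_z(y)=\mu\,u_2\big(x_0+z+y,\ a_2(x_0)+\varphi(z)\big).$$

Consider $y$ with $x_0+y\in\overline{\Omega'}$.

- If $a_1(x_0+y)\ge a_1(x_0)$, then $T_1(x_1+y)\ge t_1$, so $Z(y)=0$.
- If $a_1(x_0+y)<a_1(x_0)$, then $a_2(x_0+y)<a_2(x_0)$, so $Y_z$ is positive and harmonic near $y$.

By (5.2) and monotonicity in time, $Z\le Y_z$ when $x_0+y\in\partial\Omega'$. The maximum principle gives $Z\le Y_z$ in the bounded open set

$$G=\{y:x_0+y\in\Omega',\ a_1(x_0+y)<a_1(x_0)\}.$$

By (5.3), $G$ has interior and exterior tangent balls at $0$ of radius $c\kappa^4$. Lemma 5.1 gives one number $\alpha\in[0,C\kappa^{-4}]$ such that, for all $z$ and $|y|\le c\kappa^4$,

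$$Z\le\alpha\zeta_-+C\kappa^{-6}|y|^{3/2},\qquad Y_z\ge\alpha\zeta_--C\kappa^{-6}|y|^{3/2}.\tag{5.4}$$

For $L=L(\varepsilon_i)$ we have $\kappa^{-1}\le L^{1/40}$, $\delta\le\kappa^5$ and $\varepsilon_i\le L^{-20}$. So for $|y|\le4n\varepsilon_iL^4$, the errors in (5.3) are at most $\varepsilon_i/s$, and those in (5.4) are at most $\kappa^2\varepsilon_i$.

*Step 4: an upper bound for $s$.* Let $L=L(\varepsilon_1)$ and $\alpha_1=\max(\alpha,\kappa^2)$. For $|y|\le n\varepsilon_1L^4$,

$$T_1(x_1+y)\ge a_1(x_0+y)-\varphi(z_1)\ge t_1+(\zeta-\varepsilon_1)/s .$$

Thus $Z=0$ for $\zeta\ge\varepsilon_1$, and (5.4) gives $Z\le\alpha_1(2\varepsilon_1-\zeta)_+$.

Put $t_0=t_1-(1+2\delta)\varepsilon_1L/s$, which is positive. The same lower bound on $T_1$ shows that $u_1(x_1+y,t_0)=0$ for $\zeta>-(1+\delta)\varepsilon_1L$.

Since $T_1(x_1)=t_1$, Corollary 4.3(a) forces $s<r^+_{\varepsilon_1}(\alpha_1,e)$. As $s\ge c\kappa$, this implies $\alpha_1\ge c\kappa$. Hence $\alpha_1=\alpha$, and

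$$s<r^+_{\varepsilon_1}(\alpha,e).\tag{5.5}$$

*Step 5: a lower bound for $s$.* Now let $L=L(\varepsilon_2)$ and $l=(1-2\delta)\varepsilon_2L$. By (5.4), $Y_z\ge\alpha(-\varepsilon_2-\zeta)_+$ for $|y|\le2n\varepsilon_2L^4$.

Apply Corollary 4.3(b) to $u_2$ at the point $x_0+z+le$, with initial time $a_2(x_0)+\varphi(z)$ and slope $\alpha/\mu$. Maximizing over $z$ gives

$$a_2(x_0+le)-a_2(x_0)\le(1-3\delta)\,\varepsilon_2L/r^-_{\varepsilon_2}(\alpha/\mu,e).$$

By (5.3), the left side is at least $(1+\eta)(l-\varepsilon_2)/s\ge(1+\eta)(1-3\delta)\varepsilon_2L/s$. Hence

$$s\ge(1+\eta)\,r^-_{\varepsilon_2}(\alpha/\mu,e).\tag{5.6}$$

Take $q=-(1-C_3\delta)(\alpha/\mu)e$. Both values of $\delta$ are at most $\kappa^5$, so (5.5) and (5.6) give

$$(1+\eta)\,r(q)<(1+\kappa)\,r((1+\kappa)\mu q).$$

This contradicts (5.1). ∎

### 5.3. Proof of (1.4) and the rates

Put $\bar\omega=\kappa+\omega(3\kappa)$. Using Lemma 2.4(b), we verify (5.1) and (5.2) in each case.

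- **Case (A).** Take $\mu=1/(1+\kappa)$, so that (5.1) holds. Condition (5.2) holds if $\psi(x,t+\eta)-\psi(x,t)\ge C\bar\omega$ on $\partial\Omega\times[0,t_*+1]$. By compactness this allows $\eta\to0$ as $\varepsilon\to0$. If $\partial_t\psi\ge c$, we can take $\eta=C\bar\omega$.
- **Case (B).** Take $\mu=1/(1+\kappa)$ and $\eta=C\bar\omega$, and use the dilation. In (5.2) the left side is at most $\psi(t)$, and the right side is at least $\mu\lambda(\psi(t)-\omega(3\kappa))\ge\psi(t)$. Undoing the dilation costs $C\eta^\gamma$, by Lemma 2.4(a).
- **Case (C).** Take $\mu=1+C\bar\omega$, so that (5.2) holds. By Proposition 4.4, (5.1) holds with $\eta=C/|\log\bar\omega|$.

In all cases we obtain $T_2\le T_1+\mathcal R(\varepsilon)$ on $\{T_1\le t_*\}$, with $\mathcal R$ as in Theorem 1. The maximum principle in $\Omega\cap\{T_1<t\}$ then gives

$$u_1(\cdot,t)\le u_2(\cdot,t+\mathcal R(\varepsilon))\qquad(0<t\le t_*).\tag{5.7}$$

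This holds for any two admissible pairs with $\varepsilon_1,\varepsilon_2\le\varepsilon$.

Fix one sequence of admissible pairs with $\varepsilon_k\to0$. Along a subsequence, the latent heats converge weakly-$*$ to some $\bar\ell$. Let $(\bar u,\bar T)$ be the flow with latent heat $\bar\ell$. It is deterministic. Lemma 2.2 and convexity in time give

$$\bar u\le\liminf u_k\le\limsup u_k\le\bar u^*.$$

Now compare any admissible $(\varepsilon,g)$ with this sequence, in both directions, using (5.7). Letting $k\to\infty$ gives the inequalities in (1.4), after doubling $\mathcal R$.

By (4.3), the probability that $(\varepsilon,g)$ fails to be admissible for some $\varepsilon\le\varepsilon_0$ is at most $C\exp(-\varepsilon_0^{-\gamma/61})$. This proves (1.4).

## 6. Identification of the limit

We recall the definition of viscosity solution in [P, Section 2] for a velocity law $V=F(x,t,Du)$. Let $P=(x_0,t_0)$ and $\phi\in C^{2,1}$.

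- *Subsolution.* Every point of $\overline{\{u>0\}}$ at a positive time is a limit of points of $\{u>0\}$ at earlier times. Suppose $u^*-\phi$ has a local maximum at $P$ relative to $\overline{\{u>0\}}\cap\{t\le t_0\}$, and $\Delta\phi(P)<0$. Then $u^*(P)=0$, and at $P$ either $D\phi=0$ or $\phi_t\le F^*(P,D\phi)|D\phi|$.
- *Supersolution.* The set $\{u_*(\cdot,t)>0\}$ is nondecreasing in $t$. Suppose $u_*-\phi$ has a local minimum at $P$ relative to $\{t\le t_0\}$, and $\Delta\phi(P)>0$. Then $u_*(P)=0$, and at $P$ either $D\phi=0$ or $\phi_t\ge F_*(P,D\phi)|D\phi|$.

The next proposition completes the proof of Theorem 1.

**Proposition 6.1.** *The function $u^\varepsilon$ is a viscosity solution of (1.1), and $\bar u$ is a viscosity solution of (1.2). Both attain the data continuously.*

*Proof.* Both functions are flows. Section 2.2 and Lemma 2.4 give every requirement except the inequalities for $\phi_t$. In particular, (2.5) shows that $\overline{\{u>0\}}=\{T\le t\}$ and gives the first subsolution condition.

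Suppose that an inequality for $\phi_t$ fails at $P$. By Taylor expansion we may assume

$$\phi=\alpha\big(s(t-t_0)-(x-x_0)\cdot e\big)+\tfrac12A(x-x_0)\cdot(x-x_0),\qquad\alpha,s>0,$$

and that the extremum, equal to $0$, is strict in a small cylinder $Q=\overline{B_\rho}(x_0)\times[t_0-\rho,t_0]$. At a maximum we have $\operatorname{tr}A<0$ and $s>F^*(P,-\alpha e)$. At a minimum we have $\operatorname{tr}A>0$ and $s<F_*(P,-\alpha e)$.

*The function $u^\varepsilon$.* Consider a maximum. For small $Q$ and then small $c>0$, the function $(\phi-c)_+$ is a weak supersolution, by (2.1). By strictness, it dominates $u^\varepsilon$ on the lateral boundary, and its initial wet set contains that of $u^\varepsilon$. By Lemma 2.1, a neighborhood of $x_0$ is dry at time $t_0$. Then $T^\varepsilon(x_0)>t_0$ by (2.5), a contradiction.

At a minimum, comparison with the weak subsolution $(\phi+c)_+$ gives $u^\varepsilon(P)\ge c$, again a contradiction.

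*The function $\bar u$, at a maximum.* Take admissible pairs with $\varepsilon\to0$, and put $\hat u=u^\varepsilon(\cdot,\cdot+\mathcal R)$. By (1.4), $\bar u\le\hat u\le\bar u(\cdot,\cdot+2\mathcal R)$.

So the maximum of $\hat u^*-\phi$ over $Q\cap\overline{\{\hat u>0\}}$ is nonnegative, and it is attained at points $P_\varepsilon=(x_\varepsilon,t_\varepsilon)\to P$. Subharmonicity forces $\hat u^*(P_\varepsilon)=0$. Hence $\hat u\le(\phi-\phi(P_\varepsilon))_+$ in $Q$.

For $|x-x_\varepsilon|\le n\varepsilon L^4$,

$$\phi-\phi(P_\varepsilon)=\alpha_\varepsilon\big(s_\varepsilon(t-t_\varepsilon)-(x-x_\varepsilon)\cdot e_\varepsilon\big)+o(\varepsilon),$$

where $(\alpha_\varepsilon,s_\varepsilon,e_\varepsilon)\to(\alpha,s,e)$. For small $\varepsilon$ we have $s_\varepsilon\ge r_\varepsilon^+(\alpha_\varepsilon,e_\varepsilon)$. Corollary 4.3(a) then gives $P_\varepsilon\notin\overline{\{\hat u>0\}}$, a contradiction.

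*The function $\bar u$, at a minimum.* Put $\hat u=u^\varepsilon(\cdot,\cdot-\mathcal R)$. In the same way, $\hat u-\phi$ attains its minimum over $Q$ at points $P_\varepsilon\to P$. There $\hat u(P_\varepsilon)=0$, so $\hat u\ge\phi-\phi(P_\varepsilon)$ in $Q$.

For small $\varepsilon$ we have $s_\varepsilon\le r^-_\varepsilon(\alpha_\varepsilon,e_\varepsilon)$. Apply Corollary 4.3(b) from the time $t_\varepsilon-(1-2\delta)\varepsilon L/s_\varepsilon$. It gives $\hat u(P_\varepsilon)>0$, a contradiction. ∎

## 7. Proof of Theorem 2

**The modulus.** We may assume that $|q-q'|$ is small. Let $L$ be the largest $L_j$ with $L^5\le|q-q'|^{-1}$. Then $\log L\ge c\big|\log|q-q'|\big|$.

If $|q|\le L^{-1/2}$, both $r(q)$ and $r(q')$ are at most $CL^{-1/2}$.

Otherwise write $q=-\alpha\nu$ and $q'=-\alpha'e$. Then $|e-\nu|\le L^{-4}$ and $|\alpha'/\alpha-1|\le\delta$. By (4.2) and Proposition 4.4, both $r(q)$ and $r(q')$ equal

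$$\big(1+O(1/\log L)\big)\,r_L(\alpha,\nu).$$

This proves the estimate.

**Agreement with [P].** Let $g$ be periodic, and let $r_P$ be the velocity in [P, Theorem 1.2]. By that theorem, $r_P^*(q)\le(r_P)_*(aq)$ for $a>1$, and in case (A) our limit $\bar u$ also solves (1.2) with $r_P$.

Fix $q=-\alpha\nu\ne0$. Take $K=\overline{B_{1/2}}$, $\Omega_0=B_1$ and $\psi=c_0(1+t)$, with $c_0$ chosen so that $Du_0(\nu)=q$. Here we extend $u_0$ harmonically across $\partial B_1$.

Let $F$ be either $r$ or $r_P$, and choose $0<s^-<F_*(q)\le F^*(q)<s^+$. Put

$$\phi^\pm=(1\pm\eta)(u_0+s^\pm\alpha t)\mp Mu_0^2\pm|x-\nu|^2 .$$

For $\eta$ small and $M$ large, $\phi^+$ is a strict classical supersolution near $(\nu,0)$, and $\phi^-$ is a strict classical subsolution there.

Take a small ball around $\nu$ in which $M|u_0|\le\eta$, and then a short time interval. By Lemma 2.4, on the parabolic boundary of this cylinder we have $\phi^-\le\bar u$, and $\bar u^*\le\phi^+$ on $\{\bar T\le t\}$. By the definition of viscosity solution, both inequalities hold inside the cylinder.

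Letting $s^\pm$ approach their limits, we conclude that

$$F_*(q)\le\liminf_{l\downarrow0}\frac l{\bar T((1+l)\nu)}\le\limsup_{l\downarrow0}\frac l{\bar T((1+l)\nu)}\le F^*(q).$$

Since $r$ is continuous, this gives $(r_P)_*\le r\le r_P^*$. Hence $r(q/a)\le r_P(q)\le r(aq)$ for all $a>1$, and so $r_P=r$.

**Optimality.** The example is of the type given in [IM]. Let

$$g(x,t)=G(x_1-t),\qquad G(y)=1+\operatorname{dist}(y,\mathbb Z).$$

In the direction $e_1$ the cell solution is planar, with front

$$y'=\alpha\,G(y-t)\,L^2/(L^2+y).$$

The equation $y'=\alpha G(y-t)$ has asymptotic speed $1$ for $\frac23\le\alpha\le1$. For $\alpha>1$ its speed is

$$1+\Big(\int_0^1\frac{dy}{\alpha G(y)-1}\Big)^{-1}=1+\frac{\alpha}{2\log\big(1+\frac{\alpha}{2(\alpha-1)}\big)}.$$

This speed is continuous in $\alpha$. For $y\le2L$, the factor $L^2/(L^2+y)$ tends to $1$ uniformly. By ODE comparison, the speed therefore equals $r(\alpha,e_1)$ for $\alpha>\frac23$. Thus

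$$r(1+\eta,e_1)-r(1,e_1)\sim\frac1{2|\log\eta|}\qquad\text{as }\eta\downarrow0.\qquad∎$$
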